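\documentclass[letterpaper,11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The condensation time of the totally asymmetric zero range process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the totally asymmetric zero range process on a ring of $L$ sites with jump rates $g(k)=1+b/k+O(k^{-2})$, $b>3$, above the critical density. These rates admit neither the Bethe ansatz nor a monotone coupling. We prove that condensation is complete after time $L^2(\log L)^C$, from every initial state: the excess mass sits on one site, and the other $L-1$ occupation numbers are close in total variation to independent critical variables. For some initial states a time $o(L^2)$ is not enough. Up to the logarithm, this is the time scale predicted by Grosskinsky, Sch\"utz and Spohn and by Godr\`eche in 2003. The proof rests on an identity which shows that, because of the drive, two macroscopic condensates exchange particles as easily as if they were neighbors.
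\end{abstract}

\section{Introduction}
In the zero range process (ZRP) of Spitzer \cite{Spitzer}, a site that holds $k$ particles releases one of them at rate $g(k)$. This paper is about the totally asymmetric version (TAZRP) with $N$ particles on a ring of $L$ sites, in which the released particle moves one step to the right. For any positive rates, the stationary measure $\pi$ is proportional to the weight $\prod_z[g(1)\cdots g(\eta_z)]^{-1}$, where $\eta_z$ is the number of particles at $z$. We ask how long the transition probability takes to approach this weight when $L\to\infty$ and $N/L\to\rho$.

\subsection{Rates beyond the Bethe ansatz}
The Bethe ansatz solves the master equation when $g(k)$ is the $q$-number $[k]_q$ \cite{SW,Pov}. For these rates Korhonen and Lee \cite{KL} wrote the transition probability on $\mathbb{Z}$ as the weight above times a contour integral, and found the law of the left-most particle. Exact formulas for this model have led to precise large-time results \cite{FV,LW}. However, the $q$-numbers cannot produce the phase transition for which the ZRP is best known. That transition occurs for rates such as
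\begin{equation}\label{rates}
g(0)=0,\qquad g(k)>0\ \ (k\ge1),\qquad g(k)=1+\frac bk+O(k^{-2}),
\end{equation}
with $b>2$ \cite{Evans}. Let
\[
\nu(k)=\frac{1}{Z\,g(1)\cdots g(k)},\qquad \rho_c=\sum_{k\ge0}k\nu(k),
\]
where $Z$ makes $\nu$ a probability measure. If $\rho>\rho_c$, then under $\pi$ the excess $M=N-\rho_cL$ is carried by a single site, the \textit{condensate}, and the other sites are asymptotically independent with law $\nu$ \cite{JMP,GSS,AL}.

Much less is known about how the condensate forms. Grosskinsky, Sch\"utz and Spohn \cite{GSS} and Godr\`eche \cite{God} argued that many small condensates appear first and then compete for particles. They predicted that one survives after a time of order $L^2$ for asymmetric jumps, and of order $L^3$ for symmetric jumps. Rigorous results on this competition keep the number of sites fixed \cite{BJL,ABCJ}. The later motion of the condensate is also understood on a fixed number of sites \cite{BL,Landim,Seo}; the paper \cite{Landim} treats the TAZRP with $b>3$. For $L\to\infty$, that motion was found in \cite{AGL} for symmetric jumps and large $b$, starting from states that are already condensed. We know of no earlier proof of the predicted time scale for $L\to\infty$.

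\subsection{Transition probability at large times and the condensation time}
Throughout the paper we assume (\ref{rates}) with $b>3$, and $N/L\to\rho>\rho_c$. Let $\hat\eta$ be the list of the $L-1$ occupation numbers that follow the most occupied site of $\eta$, with ties broken uniformly at random. Put
\begin{equation}\label{dist}
d_L(t)=\max_{\eta(0)}\big\|\mathrm{Law}(\hat\eta(t))-\nu^{\otimes(L-1)}\big\|_{\mathrm{TV}} .
\end{equation}
Our main result is that $d_L(t)\to0$ for $t\ge L^2(\log L)^C$, while $d_L(t)\to1$ for $t=o(L^2)$. (See Theorem \ref{main}.) Thus the process mixes, up to a rotation of the ring, in time $L^{2+o(1)}$.

The difficulty is that the usual entropy estimates see only the symmetric part of the generator. In those estimates, carrying a particle across the ring costs a factor $L$, and a condensate needs of order $L^2$ exchanges to disappear. This leads to $L^3$. We use the drive through an identity for the generator applied to a weighted sum of partial masses. (See Lemma \ref{identity}.) For test functions that vary slowly with the occupation numbers, the identity removes the factor $L$. We then choose test functions which show that crowds of large sites, the absence of large sites, and a second condensate all produce entropy quickly. Combined with a static estimate for the small sites (see Proposition \ref{static}), this gives a logarithmic Sobolev type inequality, for time averages, with a constant of order $L^2$ up to logarithms.

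Reaching the antisymmetric part of a generator through a well-chosen test function is in the spirit of \cite{LQSY,Villani}. The static estimate uses standard tools: tensorization of entropy \cite{Ledoux}, Hardy's inequality, and moving a particle along a path \cite{KipLan}.

\subsection{Outline}
Section 2 contains the identity, the inequality that follows from it, and its three applications. In Section 3 we bound the entropy of the sites outside the condensate and prove the upper and lower bounds on the condensation time.

\section{Exchange of particles between distant sites}
\subsection{Preliminary}
The sites are $1,\dots,L$, taken modulo $L$, and $\delta_y$ is the state with one particle at $y$. The generator is
\[
\mathcal LF(\eta)=\sum_yg(\eta_y)\big[F(\eta-\delta_y+\delta_{y+1})-F(\eta)\big].
\]
By (\ref{rates}), $\nu(k)$ is comparable to $(k+1)^{-b}$, and $g(k+1)\nu(k+1)=\nu(k)$. We have $\pi(\eta)=Z_N^{-1}\prod_z\nu(\eta_z)$ with
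\begin{equation}\label{ZN}
cL^{-b}\le Z_N\le1 .
\end{equation}
For the lower bound, note that $L-1$ independent variables with law $\nu$ have sum at most $N$ with probability tending to one, and let the last site take the rest.

The letter $\eta$ denotes a state with $N$ particles and $\zeta$ a state with $N-1$ particles. We define $\pi(\zeta)$ by the same formula, with the same $Z_N$. Then for every $y$ and $F$,
\begin{equation}\label{shift}
\sum_\eta\pi(\eta)g(\eta_y)F(\eta-\delta_y)=\sum_\zeta\pi(\zeta)F(\zeta).
\end{equation}
For a probability measure $\mu=f\pi$ write $f_y=f(\zeta+\delta_y)$, and set
\[
H(\mu)=\mu(\log f),\qquad D(\mu)=\sum_\zeta\pi(\zeta)\sum_y\big(\sqrt{f_y}-\sqrt{f_{y-1}}\big)^2 .
\]
Both are convex in $\mu$. If $\mu_t$ is the law of the process at time $t$, the inequality $\log x\le x-1-(\sqrt x-1)^2$ gives the usual bound
\begin{equation}\label{decay}
\int_{t_0}^{t_0+T}D(\mu_t)\,dt\le H(\mu_{t_0})-H(\mu_{t_0+T}).
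\end{equation}

We fix an initial law, $t_0\ge0$ and $T>0$. The symbols $\E$ and $\PP$ refer to the averaged law $\bar\mu=T^{-1}\int_{t_0}^{t_0+T}\mu_t\,dt$, and
\begin{equation}\label{eps}
\epsilon=\frac{L^2}{T}\Big(1+\int_{t_0}^{t_0+T}D(\mu_t)\,dt\Big).
\end{equation}
Positive constants $c,C$ depend only on $g$ and $\rho$. We put $\ell=\log L$ and write $X\lesssim Y$ for $X\le\ell^CY$. The parameter $\Lambda$ is a fixed power of $\ell$, and the constants never depend on which power. All statements are for large $L$, uniformly in the initial law, $t_0$ and $T$.

We write $a=\max_z\eta_z$ and $S_p=\sum_z\eta_z^p$. For an occupied site $y$ and a function $F$ of the state, $F^y$ means $F(\eta-\delta_y)$. Sums involving $F^y$ run over the occupied sites.

\subsection{The exchange inequality}
\begin{definition}
A \textit{field} is a family $\varphi=(\varphi_1,\dots,\varphi_L)$ of functions on the states with $N$ or $N-1$ particles such that $\sum_z\varphi_z=0$. We put $\|\varphi\|=\sum_z|\varphi_z|$ and
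\[
\dv\varphi=\sum_yg(\eta_y)\varphi_y^y,\qquad Q(\varphi)=\sum_y\|\varphi-\varphi^y\|^2 .
\]
\end{definition}
\noindent By (\ref{shift}), $\mu(\dv\varphi)=\sum_\zeta\pi(\zeta)\sum_z\varphi_z(\zeta)f_z$. This vanishes if $f$ is unchanged by moving a particle between any two sites, however far apart they are.

\begin{lemma}\label{identity}
Let $\varphi$ be a field, $h_z=\eta_1+\dots+\eta_z$ and $\Psi=\sum_z\varphi_zh_z$. For every probability measure $\mu=f\pi$,
\begin{equation}\label{id}
\mu(\dv\varphi)=-\mu(\mathcal L\Psi)+\sum_\zeta\pi(\zeta)\sum_y(f_{y-1}-f_y)R_y(\zeta),
\end{equation}
where $|R_y(\zeta)|\le N\|\varphi(\zeta+\delta_y)-\varphi(\zeta)\|$.
\end{lemma}
\begin{proof}
By (\ref{shift}) and summation by parts around the ring,
\[
\mu(\mathcal L\Psi)=\sum_\zeta\pi(\zeta)\sum_y(f_{y-1}-f_y)\Psi(\zeta+\delta_y).
\]
Since $h_z(\zeta+\delta_y)=h_z(\zeta)+\one_{y\le z}$, we have
\[
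\Psi(\zeta+\delta_y)=\Psi(\zeta)+\sum_{z\ge y}\varphi_z(\zeta)+R_y,\qquad
R_y=\sum_z\big[\varphi_z(\zeta+\delta_y)-\varphi_z(\zeta)\big]h_z(\zeta+\delta_y).
\]
The term $\Psi(\zeta)$ contributes nothing, because $\sum_y(f_{y-1}-f_y)=0$. The second term contributes $\sum_z\varphi_z(\zeta)(f_L-f_z)=-\sum_z\varphi_z(\zeta)f_z$. This proves (\ref{id}), and the bound on $R_y$ follows from $0\le h_z\le N$.
\end{proof}

\begin{proposition}\label{exchange}
If $\|\varphi\|\le B$ everywhere, then
\[
\E[\dv\varphi]\le C\sqrt{\epsilon\,\E[Q(\varphi)]}+C\epsilon B/L .
\]
\end{proposition}
\begin{proof}
Apply (\ref{id}) to $\bar\mu$. First, $|\E[\mathcal L\Psi]|=T^{-1}|\mu_{t_0+T}(\Psi)-\mu_{t_0}(\Psi)|\le2NB/T$. Next, with $\Delta=|\sqrt{f_y}-\sqrt{f_{y-1}}|$, we have $|f_{y-1}-f_y|\le2\sqrt{f_y}\,\Delta+\Delta^2$. By the Cauchy--Schwarz inequality and (\ref{shift}), the last term of (\ref{id}) is at most
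\[
CN\sqrt{D(\bar\mu)\,\E[Q(\varphi)]}+2NB\,D(\bar\mu).
\]
Both $L^2/T$ and $L^2D(\bar\mu)$ are at most $\epsilon$.
\end{proof}

\noindent We shall need to restrict a field to a set of states. Given a function $\chi$ with values in $[0,1]$, put $d_y=|\chi-\chi^y|$, and call $\eta$ \textit{active} if $\chi>0$ or some $\chi^y>0$ at $\eta$.

\begin{lemma}\label{cutoff}
Let $\psi$ be a field, $\Gamma\ge0$ a function of $\eta$, and $\kappa\ge1$, $\alpha\in(0,1]$, $\Gamma_0>0$ constants. Suppose that at every active state
\begin{itemize}
\item[(a)] $\dv\psi\ge\Gamma/\kappa$;
\item[(b)] $Q(\psi)\le\kappa\Gamma$, and $\|\psi\|$ and all $\|\psi^y\|$ are at most $\kappa L$;
\item[(c)] all $d_y\le\alpha$, all $d_y=0$ unless $\Gamma\le\Gamma_0$, and
\[
\sum_yd_y|\psi^y_y|\le\kappa\alpha\Gamma,\qquad\sum_yd_y^2\|\psi^y\|^2\le\kappa\Gamma .
\]
\end{itemize}
Then $\E[\chi^4\Gamma]\le C\kappa^8(\epsilon+\alpha^4\Gamma_0)$.
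\end{lemma}
\begin{proof}
Let $\varphi=\chi^4\psi$. Then $\dv\varphi$ and $Q(\varphi)$ vanish at inactive states, and $\|\varphi\|\le\kappa L$. We have $|\chi^4-(\chi^y)^4|\le4(\chi+\alpha)^3d_y$. So Young's inequality gives
\[
\dv\varphi\ge\frac{\chi^4\Gamma}{\kappa}-C\kappa(\chi+\alpha)^3\alpha\Gamma\one_{\Gamma\le\Gamma_0}\ge\frac{\chi^4\Gamma}{2\kappa}-C\kappa^7\alpha^4\Gamma_0 .
\]
Also $\|\varphi-\varphi^y\|\le\chi^4\|\psi-\psi^y\|+4(\chi+\alpha)^3d_y\|\psi^y\|$, and hence $Q(\varphi)\le C\kappa(\chi^4\Gamma+\alpha^4\Gamma_0)$. With $X=\E[\chi^4\Gamma]$ and $Y=\alpha^4\Gamma_0$, Proposition \ref{exchange} yields
\[
X/(2\kappa)\le C\kappa^7Y+C\sqrt{\kappa\epsilon(X+Y)}+C\kappa\epsilon,
\]
which implies the claim.
\end{proof}

\noindent For a function $u$ on $\{0,1,\dots\}$ let $\partial u(k)=u(k)-u(k-1)$ and
\[
\A u(k)=g(k)u(k-1)-u(k),\qquad\A u(0)=-u(0).
\]

\begin{lemma}\label{uv}
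Let $u,v\ge0$ with $v(k-1)\le Cv(k)$. Put $U=\sum_zu(\eta_z)$, $V=\sum_zv(\eta_z)$, $r=U/V$ and
\[
\psi_z=u(\eta_z)-r\,v(\eta_z),\qquad e_y=|\partial u(\eta_y)|+r|\partial v(\eta_y)|,
\]
with $\psi=0$ where $V=0$. Then $\psi$ is a field and $\|\psi\|\le2U$. At a state where all $V^y\ge V/2>0$, we have $\|\psi-\psi^y\|\le2e_y$ and
\begin{equation}\label{divuv}
\dv\psi\ge\sum_z\A u(\eta_z)-r\sum_z\A v(\eta_z)-C\Big(\sum_ye_y^2\Big)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
The first two claims are immediate. Since $r-r^y=[\partial u(\eta_y)-r\,\partial v(\eta_y)]/V^y$, we have $|r-r^y|V^y\le e_y$, which gives the bound on $\|\psi-\psi^y\|$. Subtracting $\sum_z\psi_z=0$ from $\dv\psi$, we find
\[
\dv\psi=\sum_z\A u(\eta_z)-r\sum_z\A v(\eta_z)+\sum_yg(\eta_y)(r-r^y)v(\eta_y-1).
\]
The last sum is at most $C\sum_ye_yv(\eta_y)/V\le C\max_ye_y$ in absolute value.
\end{proof}

\subsection{Three families of unstable states}
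\subsubsection{Too many sites of one size}
For $K\ge1$ put
\[
s(k)=(k/K)^2e^{-k/K},\qquad G_K=\sum_zs(\eta_z).
\]
Note that $s\le1$ everywhere and $s\ge1/3$ on $[K,2K]$.

\begin{lemma}\label{crowd}
There is a constant $C_0\ge1$ such that, for $\ell^2\le K\le4N$ and $\tau\ge\ell^{C_0}(1+L/K^2)$,
\[
\E[G_K;\,G_K\ge\tau]\lesssim\epsilon+1/\tau .
\]
\end{lemma}
\begin{proof}
Write $G=G_K$. We use Lemmas \ref{cutoff} and \ref{uv} with
\[
u(k)=ks(k),\quad v(k)=k^2s(k),\quad\Gamma=G,\quad\chi=\min\{1,(2G/\tau-1)_+\}.
\]
Sites with $\eta_z>20\ell K$ change each sum below by less than $L^{-10}$, and we disregard them. For the other sites,
\[
|\partial s|\lesssim s/k,\qquad|\partial u|\lesssim s,\qquad|\partial v|\lesssim u,\qquad U\le20\ell KG .
\]
If $C_0$ is large, it follows that $G\ge\tau/3$ at active states, and that $d_y=0$ unless $G\le\Gamma_0:=2\tau$.

We have $r\le1$, and $rU=U^2/V\le G$ by the Cauchy--Schwarz inequality. Also $u^2\le v$ and $V\ge G$. Hence $V-V^y\le4u(\eta_y)\le4\sqrt V\le V/2$, and
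\[
\sum_ye_y^2\lesssim\sum_ys(\eta_y)^2+r^2\sum_yu(\eta_y)^2\le G+rU\le2G .
\]
Together with $u(k)\le k$, this gives (b).

For $k\ge1$, (\ref{rates}) gives
\[
\frac{\A u(k)}{u(k)}=\frac{b-3}k+\frac1K+O(k^{-2}+K^{-2}),\qquad
\frac{\A v(k)}{v(k)}=\frac{b-4}k+\frac1K+O(k^{-2}+K^{-2}).
\]
The two terms $1/K$ cancel in (\ref{divuv}), since $rV=U$. Therefore
\[
\sum_z\A u(\eta_z)-r\sum_z\A v(\eta_z)=(b-3)(G-rU)+rU+O\Big(\sum_{\eta_z\ge1}\frac{s(\eta_z)}{\eta_z}+rG+\frac U{K^2}\Big).
\]
The main term is at least $\min(b-3,1)G$. Splitting the sites at $k_0=\ell^{1/4}$ shows that each of the first two errors is at most $G/k_0+Lk_0^2/K^2=o(G)$. The third is at most $20G/\ell$. The last term of (\ref{divuv}) is $\lesssim\sqrt G$, which is $o(G)$ for large $C_0$. Thus $\dv\psi\ge cG$, which is (a).

For (c), we have $d_y\lesssim s(\eta_y)/(\tau\eta_y)$, so we may take $\alpha=\ell^C/\tau$. Moreover $|\psi^y_y|\lesssim u(\eta_y)+rv(\eta_y)$ and $\|\psi^y\|\lesssim U$. Using $s(k)/k^2\le K^{-2}$, we get for $G\le2\tau$
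\[
\sum_yd_y|\psi_y^y|\lesssim\frac{G+rU}\tau\le\frac{2G}\tau,\qquad
\sum_yd_y^2\|\psi^y\|^2\lesssim\frac{GU^2}{\tau^2K^2}\lesssim G .
\]
So Lemma \ref{cutoff} applies with $\kappa\lesssim1$, and $\alpha^4\Gamma_0\lesssim\tau^{-3}$.
\end{proof}

\noindent From now on $\Lambda\ge\ell^{C_0+2}$. Let $K_*$ be the largest power of $2$ not exceeding $\sqrt L$, and let $\NN=\#\{z:\eta_z\ge K_*\}$.

\begin{corollary}\label{count}
We have $\E[G_{K_*}+\NN]\lesssim1+\epsilon$ and $\E[\NN;\,\NN>\Lambda]\lesssim\epsilon+1/\Lambda$.
\end{corollary}
\begin{proof}
We have $\NN\le3\sum_KG_K$, where $K$ runs over the powers of $2$ in $[K_*,N]$. There are at most $\ell$ of them, and $L/K^2\le4$ for each. The first bound follows from Lemma \ref{crowd} with $\tau=5\ell^{C_0}$. If $\NN>\Lambda$, the terms with $G_K<\Lambda/(6\ell)$ contribute at most $\NN/2$. So the second bound follows with $\tau=\Lambda/(6\ell)$.
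\end{proof}

\subsubsection{No large sites}
\begin{lemma}\label{excess}
We have $L\,\PP(S_2\le\Lambda L)\le\Lambda^C(\epsilon+1/L)$.
\end{lemma}
\begin{proof}
Let $m=\lceil\ell\Lambda\rceil$. We use Lemmas \ref{cutoff} and \ref{uv} with
\[
u(k)=\frac1{\nu(k)}\sum_{j>k}(j-\rho_c)\nu(j),\qquad v(k)=\frac1{\nu(\min(k,m))},
\]
$\Gamma=\Gamma_0=L$ and $\chi=\min\{1,(2-S_2/(\Lambda L))_+\}$. Then $0\le u(k)\le C(k+1)^2$ and $\A u(k)=k-\rho_c$ for all $k\ge0$. The last equation also gives $|\partial u(k)|\le Ck$. Furthermore $1\le v\le\Lambda^C$ and $\A v\le Cv/m$. Indeed, $\A v$ is negative at $0$, vanishes on $[1,m]$, and equals $(g-1)v$ beyond $m$.

At an active state $S_2\le3\Lambda L$. So $U\le C\Lambda L$, $V\ge L$, $V^y\ge V/2$ and $e_y\le\Lambda^C\eta_y$. Thus $\sum_ye_y^2\le\Lambda^CL$, and (b) holds with $\kappa=\Lambda^C$. By (\ref{divuv}),
\[
\dv\psi\ge M-CU/m-\Lambda^C\sqrt L\ge M/2\ge cL .
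\]
Finally $d_y\le2\eta_y/(\Lambda L)\le\alpha:=CL^{-1/2}$, $|\psi^y_y|\le\Lambda^C\eta_y^2$ and $\|\psi^y\|\le C\Lambda L$. Since $S_3\le S_2^{3/2}$, condition (c) holds too, and $\alpha^4\Gamma_0=C/L$.
\end{proof}

\subsubsection{A second large site}
\begin{lemma}\label{second}
If $\epsilon\le1$, then $\E[(a/L)^2(\NN-1)_+]\lesssim L^{-c}+\sqrt\epsilon$.
\end{lemma}
\begin{proof}
Fix $\gamma\in(3,b)$ and $\delta>0$ with $(\gamma-1)\delta\le2(b-\gamma)$. For real $k>0$ put
\[
w(k)=\big(1+(K_*/k)^\delta\big)^{-(\gamma-1)/\delta},\qquad u(k)=kw(k),\qquad\beta(k)=b-\frac{ku'(k)}{u(k)},
\]
and let $w(0)=u(0)=0$. Then $w(k)\le\min\{1,(k/K_*)^{\gamma-1}\}$, and $w(k)\ge c$ for $k\ge K_*$. In particular $W=\sum_zw(\eta_z)$ satisfies $W\le eG_{K_*}+\NN$, so $\E[W]\lesssim1$ by Corollary \ref{count}.

With $\sigma=(K_*/k)^\delta/(1+(K_*/k)^\delta)$, we have $\beta=b-1-(\gamma-1)\sigma\ge b-\gamma$ and $k\beta'=(\gamma-1)\delta\sigma(1-\sigma)\le\beta/2$. Hence $(\beta/k)'\le-c/k^2$, and so
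\begin{equation}\label{mono}
\Big(\frac{\beta(j)}j-\frac{\beta(k)}k\Big)(k-j)\ge c\,\frac{(k-j)^2}{jk}\qquad(j,k\ge1).
\end{equation}
Since $(\log u)''=O(k^{-2})$, for integers $k\ge1$ we also have
\[
\A u(k)=u(k)\big(\beta(k)/k+O(k^{-2})\big),\qquad g(k)u(k-1)=u(k)\big(1+O(1/k)\big).
\]

Consider the field $\varphi_y=L^{-2}\sum_zu(\eta_y)u(\eta_z)(\eta_z-\eta_y)$. It satisfies $\|\varphi\|\le CL$ and $\|\varphi-\varphi^y\|\le Cw(\eta_y)$, so $Q(\varphi)\le CW$. Summing over occupied sites only, we get
\begin{align*}
L^2\dv\varphi&=\sum_{y\ne z}u(\eta_z)\big[\A u(\eta_y)(\eta_z-\eta_y)+g(\eta_y)u(\eta_y-1)\big]\\
&=\sum_{y<z}u(\eta_y)u(\eta_z)\Big[\Big(\frac{\beta(\eta_y)}{\eta_y}-\frac{\beta(\eta_z)}{\eta_z}\Big)(\eta_z-\eta_y)+2\Big]+O\Big(L^2\sum_y\frac{w(\eta_y)}{\eta_y}\Big).
\end{align*}
By (\ref{mono}), the term of the pair $y<z$ is at least $c\,w(\eta_y)w(\eta_z)\max(\eta_y,\eta_z)^2$. Keeping the pairs formed by one maximal site and another site with at least $K_*$ particles, we bound the main sum below by $ca^2(\NN-1)_+$. For the error, splitting the sites at $k_0$ gives
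\[
\sum_y\frac{w(\eta_y)}{\eta_y}\le\frac W{k_0}+Ck_0^{\gamma-2}L^{(3-\gamma)/2}.
\]
This is at most $L^{-c}(W+1)$ if $k_0$ is a small power of $L$. Proposition \ref{exchange} completes the proof.
\end{proof}

\section{The condensation time}
\subsection{Entropy outside the condensate}
Let $\mu$ be invariant under rotations of the ring. Draw $\eta$ from $\mu$, and then draw a site $x$ with probability $\eta_x^4/S_4$. Let $\mu^\circ$ be the law of $(\eta_{x+1},\dots,\eta_{x+L-1})$, and let $\HH(\mu)$ be its relative entropy with respect to $\nu^{\otimes(L-1)}$. Expectations now include the choice of $x$. For $\xi=(\xi_1,\dots,\xi_{L-1})$ with sum $|\xi|\le N$,
\begin{equation}\label{mucirc}
\mu^\circ(\xi)=L\,\mu(\eta)\,\eta_L^4/S_4,\qquad\eta=(\xi,N-|\xi|).
\end{equation}
Therefore $\HH(\mu)=\mu\big(\log[Lf\,\nu(\eta_x)\eta_x^4/(S_4Z_N)]\big)$, and (\ref{ZN}) gives
\begin{equation}\label{HH}
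H(\mu)\le\HH(\mu)+C\ell .
\end{equation}

\begin{lemma}\label{onesite}
Let $p$ be a probability measure on $\{0,\dots,N\}$ and let $K\ge1$ be an integer. The relative entropy of $p$ with respect to $\nu$ is at most
\[
C\ell\Big[\sum_{k<K}(k+1)^2\Big(\sqrt{g(k+1)p(k+1)}-\sqrt{p(k)}\Big)^2+p([K,\infty))+\nu([K,\infty))\Big].
\]
\end{lemma}
\begin{proof}
Let $F=\sqrt{p/\nu}$, so that $F\le L^C$. Since $x\log x-x+1\le C(1+\log_+x)(\sqrt x-1)^2$, the relative entropy is at most $C\ell\,\nu((F-1)^2)$. As $\nu(F)\le1=\nu(F^2)$,
\[
\nu((F-1)^2)\le2\,\mathrm{Var}_\nu(F)\le2\sum_k\nu(k)(F(k)-F(0))^2 .
\]
The terms with $k\ge K$ add up to at most $Cp([K,\infty))+C\nu([K,\infty))$, because $F(0)^2\le1/\nu(0)$. For $k<K$ use
\[
(F(k)-F(0))^2\le k\sum_{j<k}(F(j+1)-F(j))^2,\qquad\sum_{k>j}k\nu(k)\le C(j+1)^2\nu(j).
\]
Finally, $\nu(j)(F(j+1)-F(j))^2=(\sqrt{g(j+1)p(j+1)}-\sqrt{p(j)})^2$.
\end{proof}

\noindent Let $\mathcal K$ be the set of powers of $2$ in $[\ell^2,K_*]$. Put
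\[
n_K=\#\{z:K\le\eta_z<2K\},\qquad\NN^\circ=\#\{z\ne x:\eta_z\ge K_*\}.
\]

\begin{proposition}\label{static}
For every rotation invariant $\mu$,
\[
\HH(\mu)\lesssim\Lambda L^2D(\mu)+\Lambda L\,\mu\Big(\frac{S_2}{S_4}\Big)+\sum_{K\in\mathcal K}\mu\Big(n_K;\,n_K\ge\frac{\Lambda L}{K^2}\Big)+\mu(\NN^\circ)+L^{(3-b)/2}.
\]
\end{proposition}
\begin{proof}
By the tensorization of entropy \cite[Proposition 5.6]{Ledoux}, $\HH(\mu)$ is at most the sum over $z$ of the mean relative entropy, with respect to $\nu$, of the conditional law of $\xi_z$ given the other coordinates of $\xi$. We apply Lemma \ref{onesite} to each conditional law with $K=K_{x,z}$, chosen as follows. It is the smallest $K\in\mathcal K$ for which at least $\Lambda L/K^2$ sites other than $x$ and $z$ have occupation number in $[K,2K)$. If there is no such $K$, it is $K_*$. This choice depends only on the coordinates that are held fixed.

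\textit{Tail terms.} Define $K^\circ$ in the same way, but counting all sites. Then $K^\circ\le K_{x,z}$. So the last two terms in Lemma \ref{onesite}, summed over $z$, are bounded by the expectation of
\[
\#\{z\ne x:\eta_z\ge K^\circ\}+CL(K^\circ)^{1-b}.
\]
If $K^\circ=K_*$, this is at most $\NN^\circ+CL^{(3-b)/2}$. Otherwise $n_{K^\circ}\ge\Lambda L/(K^\circ)^2$, and hence $\sum_{K\in\mathcal K,K\ge K^\circ}\Lambda L/K^2\le2n_{K^\circ}$. In that case the expression is at most $\NN^\circ+C\sum_{K\in\mathcal K}n_K\one\{n_K\ge\Lambda L/K^2\}$.

\textit{Gradient terms.} For every $\zeta$ and $x$,
\begin{equation}\label{congestion}
\sum_{z\ne x}(\zeta_z+1)^2\one\{\zeta_z<K_{x,z}\}\lesssim\Lambda L .
\end{equation}
Indeed, the sites with $\zeta_z<2\ell^2$ contribute at most $C\ell^2L$. For $K\in\mathcal K$, a site with $\zeta_z\in[K,2K)$ is counted only if at most $\Lambda L/K^2+1$ sites other than $x$ lie in this class. So each class contributes at most $C\Lambda L$.

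By (\ref{mucirc}) and rotation invariance, the gradient terms add up to
\[
\sum_\zeta\pi(\zeta)\sum_x\sum_{z\ne x}(\zeta_z+1)^2\one\{\zeta_z<K_{x,z}\}\Big(\sqrt{f_zP'}-\sqrt{f_xP}\Big)^2,
\]
where, with $\eta=\zeta+\delta_x$,
\[
P=\frac{\eta_x^4}{g(\eta_x)S_4(\eta)},\qquad P'=\frac{\zeta_x^4}{S_4(\zeta+\delta_z)}\le\frac{\zeta_x^4}{S_4(\zeta)} .
\]
The square is at most $2P'(\sqrt{f_z}-\sqrt{f_x})^2+2f_x(\sqrt P-\sqrt{P'})^2$. For the first part we use $\sum_x\zeta_x^4/S_4(\zeta)=1$ and
\[
(\sqrt{f_z}-\sqrt{f_x})^2\le L\sum_y(\sqrt{f_y}-\sqrt{f_{y-1}})^2 .
\]
By (\ref{congestion}), its total is $\lesssim\Lambda L^2D(\mu)$.

For the second part, the ratio $S_4(\zeta+\delta_z)/S_4(\eta)$ is at least $1/16$ and equals $1+O(1/a)$, where $a$ is the maximum of $\eta$. Since $g(\eta_x)=1+O(1/\eta_x)$ and $\eta_x\le a$, we get $|\sqrt P-\sqrt{P'}|\le C\eta_x/\sqrt{S_4(\eta)}$. By (\ref{congestion}) and (\ref{shift}), the total of this part is $\lesssim\Lambda L\,\mu(S_2/S_4)$.
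\end{proof}

\noindent Except for $D$, the terms in Proposition \ref{static} are linear in $\mu$. We can therefore average in time and use Section 2.

\begin{proposition}\label{lsi}
If $\mu_0$ is rotation invariant, then
\[
\frac1T\int_{t_0}^{t_0+T}\HH(\mu_t)\,dt\lesssim\Lambda^C(\epsilon+L^{-c})+\frac1\Lambda+\E[\NN^\circ].
\]
\end{proposition}
\begin{proof}
The time average of $L^2D(\mu_t)$ is at most $\epsilon$. Since $n_K\le3G_K$, Lemma \ref{crowd} with $\tau=\Lambda L/(3K^2)$ bounds the third term of Proposition \ref{static} by $\ell^C(\epsilon+1/\Lambda)$. It remains to bound $L\,\E[S_2/S_4]$.

On the event $S_2\le\Lambda^2L$ we use $S_2/S_4\le1$ and Lemma \ref{excess} with $\Lambda^2$ in place of $\Lambda$. This contributes at most $\Lambda^C(\epsilon+1/L)$.

If $S_2>\Lambda^2L$, let $K$ be the power of $2$ with $2S_4/S_2\le K^2<8S_4/S_2$. Then $\ell^2\le K\le4N$, because $S_2/L\le S_4/S_2\le N^2$. The sites with $\eta_z>K$ contribute at most $S_4/K^2\le S_2/2$ to $S_2$. Hence
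\[
G_K\ge\frac{S_2}{6K^2}\ge\frac{\Lambda^2L}{6K^2},\qquad\frac{LS_2}{S_4}\le\frac{8L}{K^2}\le\frac{48\,G_K}{\Lambda^2}.
\]
By the first inequality, either $G_K\ge\ell^{C_0}(1+L/K^2)$ or $G_K\le2\ell^{C_0}$. Summing Lemma \ref{crowd} over the $O(\ell)$ possible values of $K$, we see that this case contributes $\lesssim(1+\epsilon)/\Lambda^2$. Multiplying both contributions by $\Lambda$ gives the claim.
\end{proof}

\subsection{Upper and lower bounds}
\begin{theorem}\label{main}
Assume (\ref{rates}) with $b>3$, and let $N/L\to\rho>\rho_c$. There is a constant $C$ such that the distance (\ref{dist}) satisfies
\begin{equation}\label{upper}
\lim_{L\to\infty}\ \sup_{t\ge L^2(\log L)^C}d_L(t)=0
\end{equation}
and, for every $\theta>0$,
\begin{equation}\label{lower}
\liminf_{L\to\infty}\ \inf_{t\le\theta L^2}d_L(t)\ge1-C\sqrt\theta .
\end{equation}
\end{theorem}
\begin{proof}
(\textit{Upper bound}) Rotating the initial state by a uniform amount does not change the law of $\hat\eta(t)$. So we may assume that $\mu_0$ is rotation invariant.

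We first reduce the entropy to a power of $\ell$. By (\ref{ZN}), $H(\mu_0)\le\max_\eta\log(1/\pi(\eta))\le CL$. Take $\Lambda=\ell^{C_0+2}$. Since $H(\mu_t)$ is non-increasing, (\ref{HH}), Proposition \ref{lsi} and Corollary \ref{count} give
\[
H(\mu_{t_0+T})\lesssim1+\epsilon\le1+\frac{L^2}T\big(1+H(\mu_{t_0})\big),
\]
where the last step uses (\ref{decay}). For $T=L^2\ell^{C_1}$ with $C_1$ large, this reads $H(\mu_{t_0+T})\le\frac12H(\mu_{t_0})+\ell^C$. After $\lceil2\ell\rceil$ such steps we reach a time $t_1\lesssim L^2$ with $H(\mu_{t_1})\lesssim1$.

Now take $t_0=t_1$, and let $\Lambda$ and $T$ be free again. Then $\epsilon\lesssim L^2/T$, and we assume that $T$ is so large that $\epsilon\le1$. We estimate $\E[\NN^\circ]$. Let $\mathcal S$ be the event
\[
\sum_z\eta_z\one\{\eta_z<K_*\}\le\rho_cL+M/2 .
\]
Since $\nu$ has a finite second moment, the mean of $\exp(k\one\{k<K_*\}/K_*)$ under $\nu$ is at most $\exp(\rho_c/K_*+C/K_*^2)$. By the exponential Chebyshev inequality and (\ref{ZN}), $\pi(\mathcal S^c)\le e^{-c\sqrt L}$. The entropy inequality then gives
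\[
\PP(\mathcal S^c)\le\frac{H(\bar\mu)+\log2}{\log(1/\pi(\mathcal S^c))}\lesssim L^{-1/2}.
\]
On $\mathcal S\cap\{\NN\le\Lambda\}$ the sites counted by $\NN$ hold at least $M/2$ particles, so $\NN\ge1$ and $a\ge M/(2\Lambda)$. Given such an $\eta$, the mean of $\NN^\circ$ over the choice of $x$ is at most
\[
2(\NN-1)+K_*^3N/a^4\le C\Lambda^2(a/L)^2(\NN-1)+C\Lambda^4L^{-3/2}.
\]
Indeed, $\NN^\circ\le\NN\le2(\NN-1)$ if $\NN\ge2$. If $\NN=1$, then $\NN^\circ=0$ unless $\eta_x<K_*$. We use Lemma \ref{second} on this event, Corollary \ref{count} on $\{\NN>\Lambda\}$, and $\NN^\circ\le\Lambda$ on the rest. The result is
\[
\E[\NN^\circ]\lesssim\Lambda^4(\sqrt\epsilon+L^{-c})+1/\Lambda .
\]

By Proposition \ref{lsi}, the average of $\HH(\mu_t)$ over $[t_1,t_1+T]$ is therefore
\[
\lesssim\Lambda^C\big(\sqrt{L^2/T}+L^{-c}\big)+1/\Lambda .
\]
Choose first $\Lambda$, and then $T/L^2$, to be large powers of $\ell$. We find a time $t_2\le t_1+T\lesssim L^2$ with $\HH(\mu_{t_2})\le1/\ell$. The same argument with $\mu_0=\pi$ gives $\HH(\pi)\le1/\ell$. By Pinsker's inequality, both $\mu_{t_2}^\circ$ and $\pi^\circ$ are within $\ell^{-1/2}$ of $\nu^{\otimes(L-1)}$ in total variation.

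A rotation invariant $\mu$ is recovered from $\mu^\circ$ by putting the missing particles on the remaining site and rotating uniformly. Hence
\begin{equation}\label{TV}
\|\mu_t-\pi\|_{\mathrm{TV}}\le\|\mu_{t_2}-\pi\|_{\mathrm{TV}}\le2\ell^{-1/2}\qquad\text{for all }t\ge t_2 .
\end{equation}
It follows that $\mu_t^\circ$ is within $3\ell^{-1/2}$ of $\nu^{\otimes(L-1)}$. Under $\nu^{\otimes(L-1)}$ we have $N-|\xi|\ge M/2>\max_z\xi_z$ with probability tending to one. So with probability tending to one, $x$ is the unique most occupied site. This proves (\ref{upper}).

(\textit{Lower bound}) Call the sites $L$ and $\lfloor L/2\rfloor$ special. Give the other sites independent occupation numbers with law $\nu$. With probability tending to one, at least $0.9M$ of the $N$ particles are left over, and we divide them evenly between the special sites. Let $\varsigma$ be the first time at which a special site has fewer than $M/4$ particles.

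Compare this process with one in which the special sites release particles at rate exactly $1$, their occupation numbers being allowed to become negative. Before $\varsigma$, the rates of the two processes differ only at the special sites, and by $O(1/L)$. So the relative entropy of the two path laws up to time $\min(\varsigma,\theta L^2)$ is at most $C\theta$, and their total variation distance is at most $C\sqrt\theta$.

We use Burke's theorem \cite[Section 2.1]{Kelly}: if a site starts with law $\nu$ and receives an independent Poisson stream of rate $1$, then its departures form a Poisson stream of rate $1$. Apply it site by site in the second process. The arrivals at each special site are then Poisson of rate $1$, as are its departures. By Doob's inequality, these four streams all stay within $M/20$ of their means up to time $\theta L^2$, except with probability $C\theta$. In that case $\varsigma>\theta L^2$.

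Thus, in the true process, two sites hold at least $M/4$ particles throughout $[0,\theta L^2]$ with probability at least $1-C\sqrt\theta-o(1)$. The same is true for some deterministic initial state. Under $\nu^{\otimes(L-1)}$, the probability that some coordinate is at least $M/4$ tends to zero. This proves (\ref{lower}).
\end{proof}

\begin{corollary}
Let $t_L\ge L^2(\log L)^C$, with $C$ as in Theorem \ref{main}, and let the initial states be arbitrary.
\begin{itemize}
\item[(i)] The transition probability at time $t_L$, averaged over the $L$ rotations of the final state, converges to $\pi$ in total variation.
\item[(ii)] At time $t_L$, $(a-M)/\sqrt L$ converges in law to a centered normal variable with the variance of $\nu$, and the second largest occupation number is of order $L^{1/(b-1)}$ in probability.
\end{itemize}
\end{corollary}
\begin{proof}
Part (i) is (\ref{TV}). Part (ii) follows from (\ref{upper}), the central limit theorem, and the tail of $\nu$.
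\end{proof}

\begin{remark}
For the stationary measure, part (ii) is due to Armend\'ariz and Loulakis \cite{AL}. The average over rotations in (i) is natural, because the position of the condensate is expected to change only on the much longer time scale $L^b$ \cite{Landim}.
\end{remark}

\begin{remark}
Theorem \ref{main} does not settle every part of the prediction in \cite{GSS,God}. The lower bound uses an initial state with two condensates rather than a homogeneous one, and we do not prove that the condensates have size $t^{1/2}$ at intermediate times. The logarithmic factor is presumably unnecessary. The range $2<b\le3$ remains open: the assumption $b>3$ is used in Lemmas \ref{crowd} and \ref{second}, in Proposition \ref{static}, and for the variance of $\nu$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ABCJ} I. Armend\'ariz, J. Beltr\'an, D. Cuesta and M. Jara, Fluid limit for the coarsening phase of the condensing zero-range process, arXiv:2302.05497.
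\bibitem{AGL} I. Armend\'ariz, S. Grosskinsky and M. Loulakis, Metastability in a condensing zero-range process in the thermodynamic limit, Probab. Theory Related Fields \textbf{169} (2017), 105--175.
\bibitem{AL} I. Armend\'ariz and M. Loulakis, Thermodynamic limit for the invariant measures in supercritical zero range processes, Probab. Theory Related Fields \textbf{145} (2009), 175--188.
\bibitem{BJL} J. Beltr\'an, M. Jara and C. Landim, A martingale problem for an absorbed diffusion: the nucleation phase of condensing zero range processes, Probab. Theory Related Fields \textbf{169} (2017), 1169--1220.
\bibitem{BL} J. Beltr\'an and C. Landim, Metastability of reversible condensed zero range processes on a finite set, Probab. Theory Related Fields \textbf{152} (2012), 781--807.
\bibitem{Evans} M. R. Evans, Phase transitions in one-dimensional nonequilibrium systems, Braz. J. Phys. \textbf{30} (2000), 42--57.
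\bibitem{FV} P. L. Ferrari and B. Vet\H{o}, Tracy--Widom asymptotics for $q$-TASEP, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{51} (2015), 1465--1485.
\bibitem{God} C. Godr\`eche, Dynamics of condensation in zero-range processes, J. Phys. A \textbf{36} (2003), 6313--6328.
\bibitem{GSS} S. Grosskinsky, G. M. Sch\"utz and H. Spohn, Condensation in the zero range process: stationary and dynamical properties, J. Stat. Phys. \textbf{113} (2003), 389--410.
\bibitem{JMP} I. Jeon, P. March and B. Pittel, Size of the largest cluster under zero-range invariant measures, Ann. Probab. \textbf{28} (2000), 1162--1194.
\bibitem{Kelly} F. P. Kelly, \textit{Reversibility and Stochastic Networks}, Wiley, 1979.
\bibitem{KipLan} C. Kipnis and C. Landim, \textit{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
\bibitem{KL} M. Korhonen and E. Lee, The transition probability and the probability for the left-most particle's position of the $q$-totally asymmetric zero range process, J. Math. Phys. \textbf{55} (2014), 013301.
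\bibitem{Landim} C. Landim, Metastability for a non-reversible dynamics: the evolution of the condensate in totally asymmetric zero range processes, Commun. Math. Phys. \textbf{330} (2014), 1--32.
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two, Commun. Math. Phys. \textbf{244} (2004), 455--481.
\bibitem{Ledoux} M. Ledoux, \textit{The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.
\bibitem{LW} E. Lee and D. Wang, Distributions of a particle's position and their asymptotics in the $q$-deformed totally asymmetric zero range process with site dependent jumping rates, Stochastic Process. Appl. \textbf{129} (2019), 1795--1828.
\bibitem{Pov} A. M. Povolotsky, Bethe ansatz solution of zero-range process with nonuniform stationary state, Phys. Rev. E \textbf{69} (2004), 061109.
\bibitem{SW} T. Sasamoto and M. Wadati, Exact results for one-dimensional totally asymmetric diffusion models, J. Phys. A \textbf{31} (1998), 6057--6071.
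\bibitem{Seo} I. Seo, Condensation of non-reversible zero-range processes, Commun. Math. Phys. \textbf{366} (2019), 781--839.
\bibitem{Spitzer} F. Spitzer, Interaction of Markov processes, Adv. Math. \textbf{5} (1970), 246--290.
\bibitem{Villani} C. Villani, Hypocoercivity, Mem. Amer. Math. Soc. \textbf{202} (2009), no. 950.
\end{thebibliography}
\end{document}
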